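\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\del}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\lam}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\tht}{\theta}
\newcommand{\vr}{\varrho}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
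\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Water waves at an obtuse contact angle]{Gravity water waves on a corner domain with an obtuse contact angle: well-posedness for outflow and ill-posedness for inflow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional gravity water-waves problem without surface tension beside an overhanging wall, with a moving contact point and a contact angle $\om\in(\pi/2,2\pi/3)$. The velocity is then not Lipschitz: on the free surface, at distance $r$ from the contact point, its singular part is a positive multiple of $c(t)r^{\pi/\om-1}$. We show that the sign of $c$ decides the Cauchy problem in weighted spaces of smooth functions. For $c>0$ the problem is locally well-posed. For $c<0$, generic data have no solution on any time interval, although they satisfy the Taylor sign condition and all compatibility conditions. Both cases occur arbitrarily close to rest.
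\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider an ideal irrotational fluid in a two-dimensional corner domain $\Omega_t$, bounded by a free surface $\Gamma_t$ and a straight wall $\Gamma_b$. We use a complex coordinate $z$ in which the wall is the real axis and the upward vertical is $ie^{i\be}$, where
\[
\pi/2<\be<2\pi/3 .
\]
At rest the fluid fills the sector $\{0<\arg z<\be\}$, so the wall overhangs the water like the flared side of a ship. In motion, the surface meets the wall at a point $z_0(t)$ with an angle $\om(t)$, and both are unknown. The velocity potential satisfies
\[
\mbox{(WW)}\quad\left\{\begin{array}{l}
\Delta\phi=0\ \hbox{ in }\Omega_t,\qquad \p_n\phi|_{\Gamma_b}=0,\qquad \na_z\phi\to0\ \hbox{ at infinity},\\
\Gamma_t\ \hbox{ moves with the velocity }\na_z\phi,\\
\p_t\phi+\frac12|\na_z\phi|^2+g\Im(e^{-i\be}z)\ \hbox{ is constant along }\Gamma_t .
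\end{array}\right.
\]

The weighted estimates of Ming \cite{M1} for the Dirichlet-Neumann operator, which rest on the corner theory in \cite{KMR}, were developed with this type of Cauchy problem in mind. They concern acute angles, and so does most of the nonlinear theory. Without surface tension, de Poyferr\'e \cite{P} proved a priori estimates for small angles. Ming \cite{M2} proved weighted a priori estimates for fixed acute angles in the absence of gravity. Alazard, Burq and Zuily \cite{ABZ} solved the problem at a vertical wall with a right angle, by reflection. With surface tension and friction at the contact points, local well-posedness for acute angles is due to Ming and Wang \cite{MW1,MW2}, and to Huang, Li and Wang \cite{HLW} for compressible fluids. Acute crests on the free surface, where the Taylor coefficient vanishes, are treated in \cite{KW,W,CEG}.

Obtuse angles are common in applications: John's condition on a floating body \cite{J} forces $\om\ge\pi/2$. The linear theory at such angles goes back to Isaacson \cite{I} and John, and Lannes and Ming \cite{LM} proved that the problem linearized at rest is well-posed for all angles in $(0,\pi)$. We know of no existence or non-existence theorem for the nonlinear Cauchy problem with an obtuse contact angle and no surface tension.

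\medskip

The new difficulty is the singular function $r^{\pi/\om}$ of the Neumann problem, where $r$ is the distance to the corner. Because of it, surface particles move away from the contact point with a speed proportional to
\[
c(t)\,r^{\pi/\om-1},\qquad \tfrac12<\pi/\om-1<1 .
\]
This field is not Lipschitz, and particles leave the corner ($c>0$, \emph{outflow}) or reach it ($c<0$, \emph{inflow}) in finite time. For fixed domains this effect is discussed in \cite{LZ}. The usual energy estimates need a bounded velocity gradient, so they fail. We shall use the unbounded term as the main term of the estimates. In the outflow case it stretches short waves and acts as a damping whose rate is infinite at the corner.

To state the results, we map the strip $\{0<\Im\zeta<1\}$ conformally onto $\Omega_t$, with $\Re\zeta=-\infty$ going to the corner. Let $\tht(t,\xi)$ be the angle between the wall and the tangent to $\Gamma_t$ at the image of $\xi+i$. Then (WW) becomes one equation $\cF(\tht)=0$, of second order in time. The following notions are made precise in Section 2.

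We take $\tht-\be$ in a weighted Fr\'echet space $\cX$ of smooth functions of $(t,\xi)$. Membership means that $\tht-\om$ decays like a small power of $r$ at the corner and $\tht-\be$ decays like a power at infinity, together with all derivatives. We call $\tht$ \emph{admissible} if $0<\tht<\pi$, the angle $\om$ lies in $(\pi/2,2\pi/3)$ with an arbitrarily small fixed margin, and the Taylor coefficient has a positive lower bound. A \emph{solution} is an admissible $\tht$ with $\cF(\tht)=0$. The set $\cD$ consists of the admissible initial data that satisfy the compatibility conditions of all orders. It is a Baire space, and $\cD_\pm$ is its open subset where $\pm c(0)>0$.

\begin{theorem}[Outflow]\label{out}
Every datum in $\cD_+$ has a solution on some interval $[0,T]$, $T>0$. A solution $\tht$ with $c>0$ on $[0,T]$ is the only solution on $[0,T]$ with its datum. All data close enough to this datum have solutions on $[0,T]$, and these converge to $\tht$ in $\be+\cX$ when the data converge.
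\end{theorem}

\begin{theorem}[Inflow]\label{in}
The data in $\cD_-$ that have a solution on some interval $[0,T]$, $T>0$, form a meagre subset of $\cD_-$.
\end{theorem}

No smallness is assumed in these theorems. The next one shows that both apply to waves of arbitrarily small amplitude.

\begin{theorem}[Small waves]\label{small}
Let $W\in\cX$ solve the linearized problem $\cF'(\be)W=0$ on a compact interval $I$, and assume that its linearized coefficient $c'(\be)W$ is positive on $I$. Then for small $A>0$ there are solutions $\tht_A=\be+AW+o(A)$ of {\rm(WW)} on $I$. Such $W$ and $I$ exist. Hence the state of rest lies in the closure of $\cD_+$ and of $\cD_-$, and it is a limit of data in $\cD$ that have no solution.
\end{theorem}

Thus the linear well-posedness at rest has no nonlinear counterpart in these spaces. The Taylor condition has to be supplemented by a second sign condition, at the contact point.

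\begin{remark}
The angle $2\pi/3$ is optimal in Theorem \ref{out}: for $2\pi/3<\om<\pi$ the equation forces $c=0$ (Remark \ref{120}). The same angle is classical for steady flows, see Dagan and Tulin \cite{DT}. We do not treat data with $c(0)=0$ or curved walls. Theorem \ref{in} concerns the class in which Theorem \ref{out} gives existence, and it does not exclude rougher solutions.
\end{remark}

Several ideas in the proof come from other works. The strip is used for contact points in \cite{M2}. The good unknown and the Nash-Moser method are used for water waves by Lannes \cite{L}, and the variant with an approximate inverse is that of \cite{Z,H}. The damping, and the fact that it survives commutation, are analogous to the red-shift estimate of Dafermos and Rodnianski \cite{DR} and to radial point estimates \cite{V}. The analogy between surface waves on a current and horizons is described in \cite{SU}. In our problem the damping competes with a nonlocal term of the same size, and an explicit symbol computation shows that the damping wins.

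\subsection{Organization of the paper}
Section 2 contains the spaces, the conformal formulation and its linearization. Section 3 solves the linearized problem and proves Theorem \ref{out}. Theorems \ref{in} and \ref{small} are proved in Sections 4 and 5.

\subsection{Notations}\

\noindent - $\p=\p_\xi$, $\na=(\p_t,\p_\xi)$, $\xi_-=\max(-\xi,0)$, and $I$ is a compact time interval;\\
- $\chi(\xi)$ is smooth and nonincreasing, equal to $1$ for $\xi\le-1$ and to $0$ for $\xi\ge0$;\\
- $e_{\si_-,\si_+}=\exp\big(\si_-\xi\chi+\si_+\xi(1-\chi)\big)$, and the \emph{slope} of a weight $e$ is $\p\log e$;\\
- $|\cdot|_2$ and $(\cdot,\cdot)$ refer to $L^2(\R)$ at a fixed time, and $\|\cdot\|$ to $L^2(I\times\R)$;\\
- $f=O(e^{\si\xi})$ means that $f$ and all its derivatives satisfy this bound;\\
- $\eta>0$ can be taken arbitrarily small, at the price of a constant $C_\eta$;\\
- $n_0$ is an integer, which may be increased finitely many times and never depends on the order $n$ of an estimate.

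\section{Weighted spaces and the conformal formulation}

\subsection{Definitions for weighted spaces and operators}
Fix $\del>0$ and $\ka$ with
\[
\pi+2\del<2\be,\qquad 3\be<2\pi-2\del,\qquad 3\be/2<\ka<\pi ,
\]
and put $\si_*=2\be-\ka\in(0,\be/2)$. Note that $\del<\pi/10$. Let $\cS(\si_-,\si_+)$ be the space of functions on $I\times\R$ for which all the norms
\[
\|f\|_n=\sum_{l+|\alpha|\le n}\sup\,\langle\xi\rangle^l\,\big|\na^\alpha(f/e_{\si_-,\si_+})\big|
\]
are finite, and let $\cS_\pm(\si_\pm)$ be the corresponding spaces on $\pm\xi\ge0$. We define
\[
\cX=C^\infty(I)\chi\oplus\cS(\del,-\ka),\qquad \cY=C^\infty(I)\chi\oplus\cS(\del,\be-\ka),\qquad \cB=C^\infty(I)\oplus\cS_-(\del),
\]
with the sum norms. The space $\cX_0$ is defined like $\cX$, without the variable $t$. These spaces are separable. They have the usual interpolation inequalities and smoothing operators $S_N$, obtained by cutting off at $|\xi|\sim N$ and mollifying at scale $1/N$. For functions on $[0,T]$ that are flat at $t=0$, we extend by zero and use a one-sided mollifier in $t$. The constants are then independent of small $T$.

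A map is \emph{tame} if its $n$-th norm is at most $C_n(1+\|w\|_{n+n_0})$ for all $n$, locally in $w$ for the norm $\|\cdot\|_{n_0}$. It is \emph{smooth tame} if all its derivatives are tame \cite{H}. Derivatives, products and compositions with smooth functions are smooth tame. So are the following maps of $(\mu,f)\in C^\infty(I)\times\cB$:
\begin{equation}\label{elem}
e^{\mu\xi}f\in\cS_-(\si)\quad(\inf\mu>\si),\qquad\quad \int_{-\infty}^\xi e^{\mu(\xi'-\xi)}f\,d\xi'\in\cB\quad(\inf\mu>0).
\end{equation}
Indeed, differentiating them only produces polynomials multiplied by decaying exponentials.

We shall use the convolution operators $\cC$, $\cC_+$ and $\tan\p$, whose principal value kernels are
\[
\frac1{e^{\pi x}-1},\qquad \frac1{1-e^{-\pi x}},\qquad \frac{-1}{2\sinh(\pi x/2)} .
\]
They multiply $e^{s\xi}$ by $\cot s$ for $-\pi<\Re s<0$, by $\cot s$ for $0<\Re s<\pi$, and by $\tan s$ for $|\Re s|<\pi/2$, respectively. One has $\cC_+=e^{\pi\xi}\cC e^{-\pi\xi}=-\cC^*$. The Dirichlet-Neumann operator of the strip is $K=-\p\tan\p$. Its Fourier symbol is $\tau\tanh\tau$, and
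\begin{equation}\label{Kform}
(Kv,v)=\frac12\iint k_0(\xi-\xi')\big(v(\xi)-v(\xi')\big)^2d\xi d\xi',\qquad k_0(x)=\frac{\pi\cosh(\pi x/2)}{4\sinh^2(\pi x/2)} .
\end{equation}
We call a function of $\xi$ \emph{holomorphic} if it is the trace at $\zeta=\xi+i$ of a holomorphic function on the strip that is real on $\R$ and has the same growth.

\begin{lemma}\label{ops}
{\rm(i)} $\cC$ is tame on $\cS(\si_-,\si_+)$ if $\si_\pm\in(-\pi,0)$. It is bounded on $eL^2$ if the weight $e$ is comparable to one whose slope stays in a compact subset of $(-\pi,0)$. In these classes $(\cC+i)f$ is the only holomorphic function with imaginary part $f$. The same holds for $\cC_+$ with the interval $(0,\pi)$. The mapping properties hold for $\tan\p$ with the interval $(-\pi/2,\pi/2)$.

{\rm(ii)} Let $f$ belong to $\cB$ on $\xi\le0$, with limit $f_0$, and to $\cS_+(\si)$ with $\si\in(-\pi,0)$. Then $\cC f\in f_0\xi+\cB$. If $f_0=0$, the limit of $\cC f$ is $-\int f$.

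{\rm(iii)} One has $v_\xi=-\cC_+Kv$ if $v_\xi\in\cS(\si_-,\si_+)$ with $\si_\pm\in(0,\pi/2)$. The identity also holds if $v_\xi\in L^2$ and $Kv$ decays exponentially at $-\infty$.
\end{lemma}

\begin{proof}
Each kernel is a truncated Hilbert kernel plus a kernel to which Schur's test applies. A holomorphic function that is real on both sides of the strip is, by reflection, a Laurent series in $e^{\pi\zeta}$. The growth conditions exclude every term, which gives uniqueness in (i). For (ii), note that $\cC f+\int_\xi^\infty f$ is the convolution of $f$ with the odd kernel $\operatorname{sgn}x/(e^{\pi|x|}-1)$. The first part of (iii) follows from the symbols. In the second part, $v_\xi+\cC_+Kv$ is tempered and annihilated by $\tan\p$. It is therefore constant, and it is square integrable at $-\infty$.
\end{proof}

\subsection{Transformation of the domain}
Let $\tht\in\be+\cX$ and $\om=\tht(t,-\infty)$. Assume that
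\begin{equation}\label{adm}
0<\tht<\pi,\qquad \pi+2\del<2\om,\qquad 3\om<2\pi-2\del .
\end{equation}
We put $\ga=2\om-\pi$ and $\nu=(\om-\ga)/2$. Then
\begin{equation}\label{exps}
2\del<\ga<\frac\om2<\frac{\pi-\del}3,\qquad \om-2\ga=2\pi-3\om>2\del,\qquad 2\nu=\pi-\om>\frac\pi3 .
\end{equation}
The conformal map is given on the surface by
\[
\Lambda=\be(\xi+i)+(\cC+i)(\tht-\be),\qquad Z=\frac{e^{\be(\xi+i)}}\be-\int_\xi^\infty\big(e^\Lambda-e^{\be(\xi'+i)}\big)d\xi' .
\]
It is injective, since its derivative has positive imaginary part in the strip. We write $J=|Z_\xi|$, $y=\Im Z$ and $z_0=Z(t,-\infty)\in\R$. The kinematic condition determines the complex potential $\Phi$ and the velocity $U$:
\[
\Phi_\xi=-(\cC_++i)\Im(Z_t\bar Z_\xi),\qquad U=\overline{\Phi_\xi/Z_\xi}=Z_t+bZ_\xi,\quad b\in\R .
\]
The material derivative is $D=\p_t+b\p$, and we write $D^\dagger f=f_t+(bf)_\xi$. Define the pressure $P$ by Bernoulli's law, so that $-\na_zP=G:=DU+ige^{i\be}$ on the surface. Finally set
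\[
\cF(\tht)=\frac{\Re(e^{-i\tht}G)}{\sin\tht}=-\frac{P_\xi}{y_\xi},\qquad a=-\frac{\Re G}{\sin\tht},\qquad M=\frac Ja .
\]
Then (WW) is the equation $\cF(\tht)=0$, and when it holds $a=-\p_nP$ is the Taylor coefficient. We say that $\tht$ is \emph{admissible} if \eqref{adm} holds and $\inf a>0$. The singular coefficient is
\[
c(t)=\int_\R e^{-\pi\xi}\,\Im\big((Z_t-z_0')\bar Z_\xi\big)\,d\xi .
\]

\begin{lemma}\label{structure}
The following are smooth tame functions of the admissible function $\tht$:
\begin{gather*}
\cF(\tht)\in\cY,\qquad c\in C^\infty(I),\qquad e^{-\om\xi}M\in\cB,\qquad e^{\ga\xi}b\in\cB,\\
e^{-\be\xi}M-1/g\in\cS_+(\be-\ka),\qquad b\in\cS_+(-\ka).
\end{gather*}
The limit of $e^{\ga\xi}b$ at $-\infty$ is a positive multiple of $c$.
\end{lemma}

\begin{proof}
On $\xi\ge0$, Lemma \ref{ops} gives in turn $\Lambda-\be(\xi+i)\in\cS_+(-\ka)$, $Z_t\in\cS_+(\be-\ka)$, $\Phi_\xi\in\cS_+(\si_*)$ and $U\in\cS_+(\be-\ka)$. The claims at infinity follow.

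On $\xi\le0$ we have $\Lambda\in\om\xi+\cB$. By \eqref{elem}, $Q=(Z_t-z_0')\bar Z_\xi$ lies in $\cS_-(\pi+\del)$. Since $Z_\xi=(\cC_++i)y_\xi$, Lemma \ref{ops} (ii) gives
\[
\Phi_\xi-z_0'Z_\xi=-(\cC_++i)\Im Q\in e^{\pi\xi}\big(c+\cS_-(\del)\big).
\]
Therefore
\begin{equation}\label{Ub}
U-z_0'\in e^{\pi\xi}\bar Z_\xi^{-1}\big(c+\cS_-(\del)\big),\qquad b\in e^{\pi\xi}J^{-2}\big(c+\cS_-(\del)\big).
\end{equation}
Hence $bU_\xi\in e^{(2\pi-3\om)\xi}\cB$, and $DU-z_0''\in\cS_-(\del)$ by \eqref{exps}. So $G$, $\cF(\tht)$ and $a$ belong to $\cB$. Each step is a smooth tame map.
\end{proof}

\begin{remark}\label{120}
Formula \eqref{Ub} remains valid for $2\pi/3<\om<\pi$. If $c\ne0$ it gives $e^{-i\tht}G\sim(\pi-\om)c^2e^{2\pi\xi}J^{-3}\to+\infty$ at the corner. So $\cF(\tht)=0$ forces $c=0$ for these angles.
\end{remark}

\subsection{Linearization and initial data}
Let $W\in\cX$ be a variation of $\tht$, and denote the induced variations by a dot. We introduce
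\[
H=\Im(\dot Z\bar Z_\xi),\qquad u=\Re(\dot\Phi-\bar U\dot Z).
\]
Thus $H/J$ is the normal displacement and $u$ is the trace of the Eulerian variation of $\phi$. The function $u$ is defined up to a function of $t$.

\begin{lemma}\label{lin}
The map $W\mapsto H$ is injective at each time. Both $u_\xi$ and $D^\dagger H$ belong to $\cS(\pi/3,\si_*)$, and
\begin{gather}
u_\xi=-\cC_+D^\dagger H,\qquad\hbox{so that}\quad D^\dagger H=Ku,\label{kin}\\
\cF'(\tht)W=y_\xi^{-1}\,\p\big(Du+H/M\big)+(\dot y/y_\xi)\,\p\cF(\tht).\label{dyn}
\end{gather}
The last term in \eqref{dyn} has norm $\|\cdot\|_0$ at most $C\|W\|_{n_0}\|\cF(\tht)\|_{n_0}$.
\end{lemma}

\begin{proof}
By Lemma \ref{ops}, $\dot Z/Z_\xi=(\cC+i)(H/J^2)$, which proves injectivity. The growth bounds follow from \eqref{Ub} and \eqref{exps}. The variation of $\Im(Z_t\bar Z_\xi)$ is $H_t-\p\Im(\dot Z\bar Z_t)$. Since $\bar U-\bar Z_t=b\bar Z_\xi$, varying the identity $\Im(Z_t\bar Z_\xi)+\Im\Phi_\xi=0$ gives
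\[
D^\dagger H+\Im\p(\dot\Phi-\bar U\dot Z)=0 .
\]
The function $\p(\dot\Phi-\bar U\dot Z)$ is holomorphic, so \eqref{kin} follows.

Next write $\dot Z=(\dot y/y_\xi)Z_\xi-H/y_\xi$. The Eulerian variation of $P$ is $-Du$, so the variation of $P\circ Z$ is $-Du-H/M+(\dot y/y_\xi)P_\xi$. Inserting this in $\cF=-P_\xi/y_\xi$ gives \eqref{dyn}. Finally $\dot y/y_\xi$ is bounded at $+\infty$ and grows at most linearly at $-\infty$, while $\p\cF(\tht)\in\cS(\del,\be-\ka)$.
\end{proof}

A \emph{datum} is a sequence $(\tht_j)_{j\ge0}$, with $\tht_0-\be,\tht_1,\tht_2,\ldots\in\cX_0$, having the following property: any $\tht$ with $\p_t^j\tht(0)=\tht_j$ is admissible near $t=0$, and $\cF(\tht)$ is flat at $t=0$. Such functions $\tht$ exist by Borel's lemma. The set $\cD$ of data is locally closed in a Fr\'echet space, so it is a Baire space.

A datum is determined by $(\tht_0,\tht_1)$. Indeed, by Lemma \ref{lin}, $\p_t^j\cF(\tht)$ equals $-y_\xi^{-1}\cC_+H$, with $H$ computed from $W=\p_t^{j+2}\tht$, plus terms with fewer time derivatives. This operator is injective, because $e^{-\pi\xi/3}H\in L^2$ and $\cot s\ne0$ on $\Re s=\pi/3$. The compatibility conditions say that the functions $\tht_2,\tht_3,\ldots$ determined in this way exist in $\cX_0$.

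\subsection{An iteration lemma}
We need a quantitative form of the Nash-Moser theorem with an approximate inverse \cite{Z,H}. It applies to $\cX,\cY$ and to their subspaces of functions flat at $t=0$.

\begin{lemma}\label{NM}
Suppose that for $\|w\|_{3n_0}\le1/C_0$ a smooth map $\cG$ and linear maps $V(w)$ satisfy
\begin{gather*}
\|\cG(w)\|_n\le C_n(1+\|w\|_{n+n_0}),\qquad \|\cG^{(j)}(w)(h,\dots,h)\|_0\le C_0\|h\|_{n_0}^j\quad(j=1,2),\\
\|V(w)f\|_n\le C_n\big(\|f\|_{n+n_0}+\|w\|_{n+n_0}\|f\|_{n_0}\big),\\
\|\cG'(w)V(w)f-f\|_0\le C_0\|\cG(w)\|_{n_0}\|f\|_{n_0}.
\end{gather*}
If $\eps=\|\cG(0)\|_0$ is small enough, there is $w$ with $\cG(w)=0$ and $\|w\|_n\le C_n'\eps^{9/10}$ for all $n$. The threshold and the $C_n'$ depend only on the constants above and on those of the spaces.
\end{lemma}

\begin{proof}
Let $N_0=\eps^{-1/(10n_0)}$, $N_{j+1}=N_j^{3/2}$ and $w_0=0$. Set $f_j=\cG(w_j)$, $h_j=V(w_j)f_j$ and $w_{j+1}=w_j-S_{N_j}h_j$. While the iterates stay in the ball, we have $1+\|w_{j+1}\|_n\le C_n'N_j^{2n_0}(1+\|w_j\|_n)$ for $n\ge2n_0$. Hence every norm of $w_j$, $f_j$ and $h_j$ is $\lesssim N_j^{5n_0}$.

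Assume that $\|f_j\|_0\le N_j^{-10n_0}$. Interpolation gives $\|f_j\|_n+\|h_j\|_n\le C_n'N_j^{-9n_0}$ for all $n$. So the iterates stay in the ball, and by Taylor's formula
\[
\|f_{j+1}\|_0\lesssim\|f_j\|_{n_0}^2+\|h_j\|_{n_0}^2+\|(1-S_{N_j})h_j\|_{n_0}\lesssim N_j^{-18n_0}.
\]
This closes the induction when $N_0$ is large. Summing the increments gives the result.
\end{proof}

\section{Estimates for the outflow problem}

Eliminating $H$ from the linearized equations leads to the operator
\[
\cL v=D^\dagger(MDv)+Kv .
\]
For Theorem \ref{small} the estimates must be uniform in the amplitude, so we write $\tht=\be+Aw$ with $A\in[0,1]$. For the other two theorems one takes $A=1$. By Lemma \ref{structure} and Taylor's formula, $b=Ae^{-\ga\xi}\tilde b$ on $\xi\le0$, where $\tilde b\in\cB$ is smooth tame in $(A,w)$. Throughout this section $\tht$ is admissible and
\[
\tilde b_0(t):=\tilde b(t,-\infty)>0 .
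\]
When $A=0$ we have $b=0$ and simply take $\tilde b=1$. Constants depend on $\|w\|_{n_0}$ and on the margins in the strict inequalities, but not on $A$.

The damping rate will be $d=1+Ae^{-\ga\xi}$. Let $N_i=1+\|w\|_{i+n_1}$, where $n_1$ is the loss in Lemma \ref{structure}, and take $n_0\ge n_1+10$. Since $|\om'|\lesssim A$, we have
\begin{equation}\label{coef}
\begin{gathered}
|\na^iM|\lesssim N_i\langle\xi_-\rangle^iM,\qquad |\na^ib|+|\na^id|\lesssim N_i\langle\xi_-\rangle^id,\\
|M_t|/M+|b_t|/d\lesssim1+A\xi_-\le\eta d+C_\eta,\qquad Md^2\lesssim e^{2\del\xi}\quad(\xi\le0).
\end{gathered}
\end{equation}
Derivatives in $\xi$ cost no factor $\langle\xi_-\rangle$.

To construct solutions we also allow \emph{truncated coefficients}. For large $R$ we replace $b$ by $(1-\chi(\xi+R))b$ and $M$ by $M/(1+e^{\be(\xi-R)})$, and we put $\mu=(1+e^{\del(\xi+R)})^{-1}$. The bounds \eqref{coef} hold uniformly in $R$. The original coefficients correspond to $R=\infty$ and $\mu=0$.

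We define $|f|_\pm=|(dM)^{\pm1/2}f|_2$, and likewise $\|f\|_\pm$. The energy is
\[
E(v)=\int M\big((Dv)^2+v^2\big)d\xi+(Kv,v).
\]
By \eqref{Kform}, it controls $|v_\xi|^2_{H^{-1/2}}$ and $\int e^{-\si|\xi|}v^2$ for each $\si>0$. Let $\cV$ be the class of smooth $v$ such that $v_\xi=O(e^{\si\xi})$ on $\xi\le0$ for some $\si>\sup\om/2$, and all $M^{1/2}\na^\alpha v$ are square integrable on $\xi\ge0$. By \eqref{exps}, the integrals below converge for $v\in\cV$ and there are no boundary terms at $\xi=\pm\infty$.

\subsection{Lower-order estimate near the corner}

\begin{proposition}\label{basic}
There are constants $c_1,C_*>0$ and a quadratic form $\tilde E$ with $E/2\le\tilde E\le2E$ such that the following holds for all large $R\le\infty$. If $C_*\mu d\le\fd\le C'd$ and $v\in\cV$, then
\[
\frac d{dt}\tilde E(v)+c_1|Dv|_+^2\le C\big(E(v)+|\cL v+\fd MDv|_-^2\big),
\]
where $C$ depends on $C'$ but not on $R$.
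\end{proposition}

\begin{proof}
Put $p=Dv$, $b_0=A\tilde b_0e^{-\ga\xi}$ and $\vr=\chi(\xi+R_0)b_0^{1/2}$, with $R_0$ to be chosen. Let $q_1=(9-\p^2)^{-2}$, and normalize $|f|^2_{H^{-2}}=(q_1f,f)$. We set
\[
B_1=\int M\vr^2p^2,\qquad B_2=|\vr v_\xi|_{H^{-2}}^2 .
\]
Then $|p|_+^2\lesssim B_1+E$. We denote by $\mathfrak n$ any quantity bounded by $\eta(B_1+B_2)+C_\eta E$. Examples are $\int(1+A\xi_-+e_{\del,0}\,d)Mp^2$ and $|e^{\del\xi/2}\vr v_\xi|^2_{H^{-2}}$.

\smallskip
\noindent{\bf Step 1.} The energy identity. Multiplying $\cL v$ by $2p$, we find that
\begin{equation}\label{energy}
E'+\int(D^\dagger M)p^2-\iint\frac{b(\xi')-b(\xi)}{2\sinh(\pi(\xi-\xi')/2)}\,v_\xi(\xi)v_\xi(\xi')-2(\cL v,p)
\end{equation}
equals $\frac d{dt}\int Mv^2$, which is bounded in absolute value by $CE$. Since $M\sim e^{\om\xi}$ and $b\sim e^{-\ga\xi}$, the second term is at least $2\nu B_1-C\int\mu dMp^2-\mathfrak n$. This is the damping.

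The kernel in the double integral is smooth. If $b$ is replaced by $b_0$, it becomes $b_0^{1/2}(\xi)\,b_0^{1/2}(\xi')\sinh(\ga x/2)/\sinh(\pi x/2)$, with $x=\xi-\xi'$. The last quotient is the kernel of the multiplier $q_0$ with symbol
\[
q_0(s)=\tan(\ga/2+s)+\tan(\ga/2-s),\qquad |\Re s|<(\pi-\ga)/2 .
\]
Note that $\om/2<(\pi-\ga)/2$. Now $b-\vr^2$ and its $\xi$-derivatives are bounded by $Ch^2$, where $h^2=1+(e^{\del\xi}+\mu)\vr^2$. So the kernel in \eqref{energy} differs from that of $\vr q_0\vr$ by a kernel which, with its derivatives, is bounded by $Ch(\xi)h(\xi')e^{-|x|/2}$. We obtain
\begin{equation}\label{step1}
E'+2\nu B_1\le(q_0\vr v_\xi,\vr v_\xi)+2(\cL v,p)+C_2\Big(\int\mu dMp^2+|\mu^{1/2}\vr v_\xi|^2_{H^{-2}}\Big)+\mathfrak n .
\end{equation}
The first term on the right is positive and has the same order as the damping.

\smallskip
\noindent{\bf Step 2.} A correction of the energy. Let $q=q_0+\eps_1q_1$ with $0<\eps_1\le1$, and let $k=\cC\vr q\vr$. By Lemma \ref{ops} (iii), $(q\vr v_\xi,\vr v_\xi)=(kv_\xi,Kv)$. Substituting $Kv=\cL v-D^\dagger(Mp)$ gives
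\begin{equation}\label{virial}
\frac d{dt}(kv_\xi,Mp)+(q\vr v_\xi,\vr v_\xi)=(kp_\xi,Mp)+(kv_\xi,\cL v)+([D,k\p]v,Mp),
\end{equation}
where $[D,k\p]v=k_tv_\xi+b\p kv_\xi-k\p(bv_\xi)$.

By Lemma \ref{ops}, the factors $M^{1/2}$ and $(Md^{\pm1})^{1/2}$ can be moved through $\cC$ in $L^2$ estimates. Here a truncated $M$ is bounded by the original one. The operator $q$ gains four derivatives and admits weights of slope at most $\om/2$ in absolute value. Since $\vr^2\lesssim d$, $|\vr_t|\lesssim d\vr$ and $M^{1/2}d\lesssim e^{\del\xi}$, we get
\begin{gather*}
|M^{1/2}kv_\xi|_2\le Ce^{-\del R_0}E^{1/2},\\
|kv_\xi|_++\big|(M/d)^{1/2}[D,k\p]v\big|_2\lesssim|e^{\del\xi}\vr v_\xi|_{H^{-2}}+E^{1/2}.
\end{gather*}
The constant in the first line is independent of $R_0$, and we fix $R_0$ so that $|(kv_\xi,Mp)|\le E/4$. The second line shows that $|kv_\xi|_+^2$ and the last term in \eqref{virial} are of type $\mathfrak n$.

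\smallskip
\noindent{\bf Step 3.} Comparison with the damping. The same weighted bounds give $|(k\p p_1,Mp_2)|\lesssim|p_1|_+|p_2|_+$. So, up to $\mathfrak n$, we may replace $p$ by $\chi(\xi+R_1)p$ in $(kp_\xi,Mp)$, with $R_1$ as large as we wish. We then replace $\vr$ by $b_0^{1/2}$, and $M$ by its leading part $M_0=m_0(t)e^{\om\xi}$. The weighted kernels decay exponentially, so this costs $o(1)|p|_+^2$ as $R_1\to\infty$.

In terms of $(M_0b_0)^{1/2}\chi(\xi+R_1)p$, the resulting form is a Fourier multiplier. With $s=-\nu-i\tau$, its symbol is
\[
s\,q_0(s-\ga/2)\cot(s-\ga)=\frac{2(\nu+i\tau)\sin\ga}{\Theta},\qquad \Theta=\sin\ga+\sin(\om+2i\tau),
\]
plus $\eps_1$ times a bounded symbol. We have $\Re\Theta\ge\sin\ga+\sin\om$. Because $\om$ is obtuse, $\tau\Im\Theta=\tau\cos\om\sinh2\tau\le0$. Therefore
\[
\Re\frac{2(\nu+i\tau)\sin\ga}\Theta\le\frac{2\nu\sin\ga}{\sin\ga+\sin\om}\le\nu ,
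\]
where we used $\sin\ga<\sin(\pi/3)<\sin\om$. For small $\eps_1$ we conclude that
\begin{equation}\label{step3}
(kp_\xi,Mp)\le\tfrac32\nu B_1+\mathfrak n .
\end{equation}

\smallskip
\noindent{\bf Step 4.} Conclusion. Define $k_\mu$ like $k$, with $(\vr,q)$ replaced by $(\mu^{1/2}\vr,q_1)$. Step 2 applies to $k_\mu$, and now
\[
|(k_\mu v_\xi,Mp)|\lesssim e^{-\del R}E,\qquad |(k_\mu p_\xi,Mp)|\lesssim\int\mu dMp^2 .
\]
Put $\tilde k=k+C_2k_\mu$ and $\tilde E=E+(\tilde kv_\xi,Mp)$. Adding \eqref{step1} and the two identities \eqref{virial}, and using \eqref{step3}, we get
\[
\tilde E'+\tfrac12\nu B_1+\eps_1B_2\le(\cL v,2p+\tilde kv_\xi)+C_*\int\mu dMp^2+\mathfrak n
\]
for some $C_*$. Write $\cL v=(\cL v+\fd Mp)-\fd Mp$. The term $-2\int\fd Mp^2$ absorbs the integral containing $\mu$, and $(\fd Mp,\tilde kv_\xi)$ is of type $\mathfrak n$. The Cauchy-Schwarz inequality finishes the proof.
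\end{proof}

The functions $u$ of Lemma \ref{lin} may grow at infinity. To handle this we use the weight $\varpi=e_{0,\be}$, for which $u/\varpi\in\cV$. In Section 4 we also need $\varsigma=e_{3,0}$.

\begin{lemma}\label{weights}
Let $R=\infty$ and $v\in\cV$. Then
\begin{gather*}
\big|M^{-1/2}\big(\varpi^{\mp1}\cL(\varpi^{\pm1}v)-\cL v\big)\big|_2\lesssim|M^{1/2}Dv|_{L^2(\xi>-1)}+|M^{1/2}v|_2,\\
|M^{-1/2}[K,\varsigma]v|_2\lesssim|M^{1/2}v|_2 .
\end{gather*}
The first bound holds uniformly for the weights $\varpi/(1+\eps\varpi)$, $0\le\eps\le1$.
\end{lemma}

\begin{proof}
The commutator with $D^\dagger MD$ is supported in $\xi\ge-1$, where $b$ is bounded. The commutator with $K$ has kernel $k_0(\xi-\xi')\big(1-\varpi^{\pm1}(\xi')/\varpi^{\pm1}(\xi)\big)$, which vanishes if $\xi,\xi'\le-1$. Multiply it by $M(\xi)^{-1/2}M(\xi')^{-1/2}$. The result is a bounded multiple of a truncated Hilbert kernel, plus a kernel bounded by $Ce^{-\pi|\xi-\xi'|/6}$. The same is true for $[K,\varsigma]$, because $\varsigma\lesssim\min(1,M)$.
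\end{proof}

\subsection{Higher-order regularity near the corner}
For the source and the solution we use the norms
\begin{gather*}
[F]_n=\sum_{|\alpha|\le n}\|\na^\alpha F/e_{\pi/3,\be/2}\|,\\
\|u\|_{n;\si}=\sum_{|\alpha|\le n}\Big(\sup_{\xi\le0}e^{-\si\xi}|\na^\alpha u_\xi|+\sup_{\xi\ge0}e^{-\be\xi/2}|\na^\alpha u|\Big).
\end{gather*}

\begin{proposition}\label{high}
Let $R=\infty$ and let $t_0$ be interior to $I$. Suppose that $F$ vanishes for $t\le t_0$ and all $[F]_n$ are finite. Then there is a unique $u\in\cV$ that vanishes for $t\le t_0$ and solves $\cL u=F$. Moreover,
\[
\|u\|_{n;\pi/3}\le C_n\big([F]_{n+n_0}+\|w\|_{n+n_0}[F]_{n_0}\big).
\]
\end{proposition}

\begin{proof}
Uniqueness follows from Proposition \ref{basic}. For existence we take truncated coefficients, replace $F$ by $\chi(\xi-R)F$, and study
\begin{equation}\label{trunc}
\cL u+\fd_0MDu=F,\qquad \fd_0=C_*\mu d .
\end{equation}

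\smallskip
\noindent{\bf Step 1.} Solution of \eqref{trunc} in $\cV$. Constants in this step may depend on $R$. Now $b$ is bounded with all its derivatives and vanishes near $-\infty$. In the coordinates of its flow, \eqref{trunc} reads
\[
(\hat Mu_t)_t+\hat Nu_t+\hat K(t)u=\hat F .
\]
Here $\hat M>0$ and $\hat N\ge0$ are bounded and decay exponentially at $-\infty$, and $|\hat M_t|\le\eta\hat N+C_\eta\hat M$. By \eqref{Kform}, $\hat K(t)$ is a smooth family of symmetric forms, comparable to $K$, on the Hilbert space $\mathcal H$ with squared norm $(Ku,u)+\int e_{\del,0}u^2$.

We apply the Galerkin method in $\mathcal H$, differentiate $j$ times in $t$, and test with $\p_t^{j+1}u$. Terms containing derivatives of $\hat K$ are integrated by parts in time. The term with $\hat M_t\p_t^{j+1}u$ is controlled by the bound on $\hat M_t$. The other commutators contain $\p_t^iu$ with $i\le j$, and are controlled by its norm in $\mathcal H$. This gives a solution with $D^ju\in L^\infty(I;\mathcal H)$ for all $j$.

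Return to the variable $\xi$ and apply $D^j$ to \eqref{trunc}. The commutator $[D^j,K]u$ is a sum of pseudodifferential operators of order zero applied to $\p D^iu$, $i<j$. Since $K$ is elliptic, induction on $m$, and on $j$ for fixed $m$, gives $\p D^ju\in L^\infty H^m$ for all $j,m$. So all derivatives of $u$ are in $L^2(\xi>0)$ and grow at most polynomially at $-\infty$. The equation now gives $Ku=O(e^{\pi\xi/3})$ on $\xi\le0$, and Lemma \ref{ops} (iii) gives $u\in\cV$.

\smallskip
\noindent{\bf Step 2.} Commutation. From now on constants are independent of $R$. Let $n\ge3$, $p=Du$ and $v_k=\p_t^{n-k}\p^ku$. Leibniz' rule gives
\begin{equation}\label{comm}
\begin{split}
\cL v_k&+\big(\fd_0M+k(2b_\xi M+bM_\xi)\big)Dv_k=\p_t^{n-k}\p^kF-kM_\xi Dv_{k-1}\\
&-(n-k)\big(M_tDv_k+(2b_tM+bM_t)Dv_{k+1}\big)+\cR .
\end{split}
\end{equation}
Here and below $\cR$ denotes terms that satisfy, by \eqref{coef},
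\[
|\cR|\lesssim\langle\xi_-\rangle^{n+2}\sum_{m\le n-1}N_{n+1-m}\big(dM|\na^mp|+d^2M|\na^mu_\xi|\big).
\]
The difference $dM(\p_t^{n-k}\p^kp-Dv_k)$ is also of this type.

Before truncation, $2b_\xi+bM_\xi/M=b\,(\om-2\ga+O(e^{\del\xi}))$. This is nonnegative near $-\infty$ because $\om<2\pi/3$. The truncation of $b$ only adds a nonnegative term. So the coefficient on the left of \eqref{comm} has the form $\fd M$ allowed in Proposition \ref{basic}, up to a bounded multiple of $M$.

The coefficient of $Dv_{k+1}$ exceeds the damping by the factor $1+A\xi_-$, since the angle varies in time. We compensate by giving each $\xi$-derivative the weight
\[
\lam=(1+Ae^{-\del\xi})^\eps,\qquad 0<\eps<1/(4n^2).
\]
It satisfies $1+A\xi_-\le C_\eps\lam$ and $\lam\lesssim d^\eps$, and its slope is at most $\eps\del$ in absolute value. Put $\|f\|_\flat=\|f\|_-+\|f\|_+$ and
\[
X_k=\|\lam^kDv_k\|_+\quad(0\le k\le n),\qquad Y_k=\|\lam^kv_k\|_\flat\quad(1\le k\le n),
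\]
with $Y_0=X_{n+1}=0$. These norms are taken over $t\le t_1$, for an arbitrary $t_1\in I$. The lower-order terms are collected, over all of $I$, in
\[
L_n=\sum_{m\le n-1}N_{n+1-m}\|e^{\del\xi_-/(2n)}\na^mp\|_++\sum_{m\le n-2}N_{n+1-m}\|e^{-\del\xi_-}\na^mu_\xi\|_\flat .
\]
We denote by $\mathfrak h$ any quantity bounded by
\[
\eta\sum_l(X_l+Y_l)+C_{\eta,\eps}\Big([F]_n+L_n+\sum_l\Big(\int_{t_0}^{t_1}E(\lam^lv_l)\,dt\Big)^{1/2}\Big).
\]
Then $\|\lam^n\cR\|_-\le\mathfrak h$. For the terms containing $\na^{n-1}u_\xi$, this holds because $\lam^n\langle\xi_-\rangle^{n+2}d^2M\to0$ at $-\infty$. Since $\lam^2/d\le\eta d+C_\eta$, we also have $\|\lam^{l+1}MDv_l\|_-\le\mathfrak h$. This covers the terms with $M_\xi$ and $M_t$ on the right of \eqref{comm}.

For $k\ge1$ write $v_k=\p v'$, with $v'=\p_t^{n-k}\p^{k-1}u$. Equation \eqref{trunc} gives
\[
Kv'=\p_t^{n-k}\p^{k-1}F-MDv_{k-1}-bMDv_k+\cR .
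\]
We apply Lemma \ref{ops} (i), (iii) with the weight $\lam^{-k}(dM)^{1/2}$, formed with the original $M$. This controls $v_k$ on $\xi\le0$, and the energy controls it on $\xi\ge0$. Hence
\begin{equation}\label{YX}
Y_k\le CX_k+\mathfrak h .
\end{equation}

Now apply Proposition \ref{basic} to $\lam^kv_k\in\cV$. For $k\ge1$, commuting $\lam^k$ with the equation produces $[K,\lam^k]v_k+2M(D\lam^k)Dv_k$ and a term of type $\lam^k\cR$. The kernel of $[K,\lam^k]\lam^{-k}$ is $k_0(\xi-\xi')(\lam^k(\xi)/\lam^k(\xi')-1)$, so the first two terms have norm $\|\cdot\|_-$ at most $C\eps(Y_k+X_k)$. Using \eqref{YX}, we obtain
\[
\sup_{t\le t_1}E(\lam^kv_k)^{1/2}+X_k\le C\eps X_k+C_\eps X_{k+1}+\mathfrak h ,
\]
with $C$ independent of $\eps$. Fix $\eps$ with $C\eps\le1/2$. The system is triangular, so we solve it from $k=n$ down to $k=0$. We then choose $\eta$ small and apply Gronwall's lemma. With $\cN_n=\|\na^np\|_++\|\na^{n-1}u_\xi\|_\flat$, the result is
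\begin{equation}\label{top}
\cN_n+\sum_k\sup_IE(\lam^kv_k)^{1/2}\lesssim[F]_n+L_n .
\end{equation}

\smallskip
\noindent{\bf Step 3.} The lower-order terms. Let $\ell=\|e^{\del\xi_-/2}p\|_++\|u_\xi\|_\flat$, and define $h\le1$ by $h^{1-n}=N_{n+1}$. By interpolation $N_i\lesssim h^{2-i}$ for $2\le i\le n+1$. On a square of side $\rho$ one has
\[
\|\na^mf\|\lesssim\rho^{j-m}\|\na^jf\|+\rho^{-m}\|f\|,\qquad m<j .
\]
We take $\rho=\eta he^{-\del\xi_-/(2n)}$. On such squares all our weights are comparable to constants. Summing over the squares gives
\begin{equation}\label{low}
L_n\le C\eta\,\cN_n+C_\eta N_{n+1}\ell .
\end{equation}

It remains to bound $\ell$. Write $p=u_t+bu_\xi$, and bound $u_t$ on $\xi\le0$ by integrating $u_{t\xi}$. Since $(dM)^{1/2}\lesssim e^{\pi\xi/6}$ and $d^2M\lesssim e^{2\del\xi}$ there, we get
\[
\|e^{\del\xi_-}p\|_+\lesssim\|p\|_++\|u_\xi\|_\flat+\|e^{-\del\xi_-}\na u_\xi\|_\flat\lesssim\cN_3+\ell .
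\]
Hence $\|e^{\del\xi_-/2}p\|_+\le\eta(\cN_3+\ell)+C_\eta\|p\|_+$. Arguing as for \eqref{YX}, and interpolating again,
\[
\begin{split}
\|u_\xi\|_\flat&\lesssim[F]_0+\|\na p\|_++\|p\|_++\|M^{1/2}u_\xi\|\\
&\le\eta\,\cN_3+C_\eta\big([F]_0+\|e^{\del\xi_-/2}p\|_++\|M^{1/2}u\|\big).
\end{split}
\]
Proposition \ref{basic} bounds $\|p\|_++\|M^{1/2}u\|$ by $C[F]_0$. So $\ell\le\eta\,\cN_3+C_\eta[F]_0$. Now \eqref{top} and \eqref{low} with $n=3$ give $\ell\lesssim[F]_3$. For general $n$ they give
\[
\cN_n+L_n+\sum_k\sup_IE(\lam^kv_k)^{1/2}\lesssim[F]_n+N_{n+1}[F]_3 .
\]

\smallskip
\noindent{\bf Step 4.} Passage to the limit. By Sobolev embedding, we have the required tame bound for $\|u\|_{n;\si}$ with some $\si>0$, and for $M^{1/2}\na^\alpha u$ in $L^2(\xi>0)$. As $R\to\infty$, a subsequence converges locally with all derivatives to a solution of $\cL u=F$ with the same bounds. By \eqref{exps}, on $\xi\le0$ and for $\si>0$,
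\begin{equation}\label{gain}
u_\xi=O(e^{\si\xi})\quad\Longrightarrow\quad D^\dagger(MDu)=O(e^{\pi\xi/3})+O(e^{(\si+2\del)\xi}).
\end{equation}
So the identity $u_\xi=-\cC_+(F-D^\dagger MDu)$ improves $\si$ to $\min(\pi/3,\si+2\del)$, with a fixed loss of derivatives. We reach $\pi/3$ after finitely many steps.
\end{proof}

\subsection{Recovering the free surface}
For $\ff\in\cY$ put $f=\int_{-\infty}^\xi y_\xi\ff\,d\xi'$. By \eqref{elem}, $f$ belongs to $J\cB$ on $\xi\le0$ and to $\cS_+(\si_*)$. In view of Lemma \ref{lin}, we consider the system
\begin{equation}\label{system}
Du+H/M=f,\qquad D^\dagger H=Ku .
\end{equation}
The next result extracts from a solution the variations of the contact point and of the contact angle.

\begin{proposition}\label{recover}
Let $(u,H)$ solve \eqref{system} on $I$, with all $\|u\|_{n;\si}$ finite for some $\si>0$. Assume that $u(t_1),H(t_1)\in\cS_+(\si_*)$ at one time $t_1$. Then $(u,H)$ comes from a variation $W\in\cX$. It satisfies tame estimates in terms of $\ff$, the norms $\|u\|_{n;\si}$ and these data at $t_1$.
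\end{proposition}

\begin{proof}
The proof consists of a fixed number of tame operations.

On $\xi\ge0$ we start from $u=O(e^{\be\xi/2})$ and $H=O(e^{3\be\xi/2})$. Integrating $H_t=Ku-(bH)_\xi$ from $t_1$ gives $H=O(e^{\be\xi/2})$. Then $u_t=f+O(1)$, so $u\in\cS_+(\si_*)$. A second integration of $H_t$ gives $H\in\cS_+(\si_*)$.

On $\xi\le0$, iterating \eqref{gain} gives $u_\xi=O(e^{\pi\xi/3})$. Since $\ga<\pi/3$, the functions $Du$ and $H/M$ have limits at $-\infty$. Let $\rho(t)=-\lim H/y_\xi$. Translation along the wall by $\rho(t)$ corresponds to
\[
H^*=-\rho y_\xi,\qquad u^*=\Re(\rho'Z-\rho\bar U).
\]
From $DZ=U$ and the definition of $a$ we compute
\[
D^\dagger H^*=-\Im\p(\rho'Z-\rho\bar U),\qquad Du^*+H^*/M=\rho''\Re Z-\rho g\sin\be .
\]
So $\tilde u=u-u^*$ and $\tilde H=H-H^*$ satisfy
\[
\tilde u_\xi=-\cC_+D^\dagger\tilde H,\qquad D\tilde u+\tilde H/M\in C^\infty(I)+J\cB,\qquad \tilde H/M\to0 .
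\]
Suppose that $\tilde u_\xi=O(e^{\si\xi})$ with $\si\ge\pi/3$, which is true for $\si=\pi/3$. The terms depending only on $t$ must cancel, so
\[
\tilde H/M+b\tilde u_\xi+\int_{-\infty}^\xi\tilde u_{t\xi}\in J\cB .
\]
As $2\om-\ga=\pi$, it follows that $D^\dagger\tilde H=O(e^{(\pi-\del/2)\xi})+O(e^{(\si+2\del)\xi})$. This improves $\si$ until it reaches $\pi-\del/2$. At that point $\si-\ga-\om>3\del/2$, so $\tilde H/J^2\in\cB$.

Define $Y=(\cC+i)(H/J^2)$ and $\dot Z=YZ_\xi$. The function $1/Z_\xi$ is holomorphic with imaginary part $-y_\xi/J^2$. Hence
\[
\dot Z=\rho+\tilde YZ_\xi,\qquad \tilde Y=(\cC+i)(\tilde H/J^2)\in h_1(t)\,\xi+\cB ,
\]
with $h_1$ real. Since $\Lambda_\xi\in\om+\cS_-(\del)$, the function
\[
W=\Im(\dot Z_\xi/Z_\xi)=\Im(\tilde Y_\xi+\Lambda_\xi\tilde Y)
\]
belongs to $\cB$. It also belongs to $\cS_+(-\ka)$, because $Y$ does. By the uniqueness in Lemma \ref{ops}, $\dot Z$ is the variation of $Z$ induced by $W$. So $W$ induces $H$, and then $u_\xi$ by \eqref{kin}.
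\end{proof}

\begin{corollary}\label{inverse}
There are linear maps $V(\tht):\cY\to\cX$ that satisfy tame estimates uniformly in $A$, and
\[
\|\cF'(\tht)V(\tht)\ff-\ff\|_0\lesssim\|\cF(\tht)\|_{n_0}\|\ff\|_{n_0}.
\]
The same holds for the subspaces of functions on $[0,T]$ flat at $t=0$. In that case the constants are uniform as $T\to0$, if $\tht$ is a flat perturbation of a fixed function.
\end{corollary}

\begin{proof}
Extend $w$ and $\ff$ a little to the left by a linear tame extension, and cut off $\ff$ so that it vanishes for $t\le t_0$. Flat functions are extended by zero. Let $u^0=(1-\chi)\int_{t_0}^tf\,dt'$ and
\[
F=D^\dagger\big(M(f-Du^0)\big)-Ku^0 .
\]
The norms $[F]_n$ are finite and tame, because $\si_*<\be/2$. Let $u^1$ solve $\cL u^1=F$, and put $u=u^0+u^1$ and $H=M(f-Du)$. Then \eqref{system} holds, and Proposition \ref{recover} gives $W=:V(\tht)\ff$. The error estimate is that of Lemma \ref{lin}.
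\end{proof}

\subsection{Proof of Theorem \ref{out}}\

\noindent{\bf Step 1.} Existence. Let $\tht^a$ have the given Taylor coefficients at $t=0$. It is admissible with $c>0$ near $t=0$. The map $\cG(w)=\cF(\tht^a+w)$ acts on functions on $[0,T]$ that are flat at $0$. By Lemma \ref{structure} and Corollary \ref{inverse}, it satisfies the hypotheses of Lemma \ref{NM} uniformly for small $T$. Since $\|\cG(0)\|_0\to0$ as $T\to0$, we obtain a solution.

\smallskip
\noindent{\bf Step 2.} Uniqueness. Let $\tht$ be a solution with $c>0$. Suppose first that $\cF'(\tht)W=0$ and $W$ is flat at $0$. By Lemma \ref{lin} we can normalize $u$ so that $Du=-H/M$ and $u(0)=0$. Then $\cL u=0$. Proposition \ref{basic} and Lemma \ref{weights}, applied to $u/\varpi$, give $u=0$. So $H=0$ and $W=0$. Thus $V(\tht)$ is a two-sided inverse on flat functions.

If $\tht+W$ is a second solution with the same datum, then $W$ is flat at $0$ and $\cF'(\tht)W$ is quadratic in $W$. On $[0,T']$ we get
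\[
\|W\|_0\lesssim\|W\|_{2n_0}^2\lesssim\|W\|_0\|W\|_{4n_0},
\]
uniformly for small $T'$. The last factor tends to $0$ with $T'$, so $W=0$ near $t=0$. The argument can be restarted at any later time.

\smallskip
\noindent{\bf Step 3.} Continuous dependence. The map from $\cX$ to the Taylor coefficients at $0$ is onto, and hence open. So for a sequence of data converging to that of $\tht$, we can choose $\tht^a_m\to\tht$ on $[0,T]$ with these Taylor coefficients. Then $\cF(\tht_m^a)$ is flat at $0$ and tends to zero. Lemma \ref{NM} gives solutions $\tht_m^a+w_m$ with $w_m$ flat and $w_m\to0$. \qed

\section{The inflow problem}

Time reversal preserves the equation and changes the sign of $c$. So Theorem \ref{in} is equivalent to the following statement: the \emph{final} data of solutions with $c>0$ form a meagre subset of $\cD_+$. In this section $\tht$ is such a solution on $I=[0,T]$, with $A=1$ and $R=\infty$. The constants in our estimates are uniform for $\tht$ in a neighbourhood of a given solution.

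\subsection{A constraint on the final data}
Let $|f|_*$ be the norm dual to $\big((K\psi,\psi)+\int M\psi^2\big)^{1/2}$. At $t=T$ we define
\[
E_w(v)=E(\varsigma v)+|M^{1/2}v|_2^2+|MDv|_*^2,\qquad \varsigma=e_{3,0}.
\]
We have $E_w\lesssim E$, and $E_w$ is much smaller than $E$ for short waves near the corner. For solutions, however, the reverse inequality holds.

\begin{proposition}\label{constraint}
If $\cL u=0$ on $I$ and $v=u/\varpi\in\cV$, then
\begin{equation}\label{constr}
E(v)(T)+\|M^{1/2}v\|^2\le C_\tht E_w(v).
\end{equation}
\end{proposition}

\begin{proof}
\noindent{\bf Step 1.} A weak bound by duality. Let $F\in C_c^\infty((0,T)\times\R)$, and let $\psi$ solve $\cL\psi=F$ as in Proposition \ref{high}. Apply Proposition \ref{basic} and Lemma \ref{weights} to $\varpi\psi/(1+\eps\varpi)$, and let $\eps\to0$. This gives $\sup_IE(\varpi\psi)\lesssim\|M^{-1/2}\varpi F\|^2$. By Green's formula,
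\[
\iint uF=\int M(uD\psi-\psi Du)\,d\xi\Big|_{t=T}\lesssim E_w(v)^{1/2}\|M^{-1/2}\varpi F\| .
\]
Therefore $\|M^{1/2}v\|^2\lesssim E_w(v)$.

\smallskip
\noindent{\bf Step 2.} A backward bound with a vanishing weight. Let $\tilde v=\varsigma v$. By Lemma \ref{weights} and the bound $\varsigma d^2\lesssim1$,
\[
\big|M^{-1/2}\big(\cL\tilde v-2Mb(\varsigma_\xi/\varsigma)D\tilde v\big)\big|_2^2\lesssim E(\tilde v)+|M^{1/2}v|_2^2 .
\]
We use \eqref{energy} for $\tilde v$. After integrating by parts in both variables, the double integral is bounded by $C|d^{1/2}\tilde v|_2^2\lesssim|M^{1/2}v|_2^2$. The remaining coefficient of $(D\tilde v)^2$ in $E(\tilde v)'$ is $4Mb\varsigma_\xi/\varsigma-D^\dagger M$. It is asymptotic to $(12-2\nu)Mb>0$ at $-\infty$, so it is at least $-CM$ everywhere. Hence $E(\tilde v)'\ge-CE(\tilde v)-C|M^{1/2}v|_2^2$. Integrating backward from $T$ and using Step 1, we get
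\[
\|\varsigma M^{1/2}Dv\|^2\lesssim E_w(v).
\]

\smallskip
\noindent{\bf Step 3.} A forward bound that does not involve the initial data. Let $p=Dv$, and fix $N\ge3$ with $d^{1-N}\lesssim\varsigma^2$. Proposition \ref{basic} and Lemma \ref{weights} give $\tilde E'+c_1|p|_+^2\le CE$. Multiplying by $t^N$, we find
\[
E(T)+\iint t^NdMp^2\lesssim\int_0^Tt^{N-1}E\,dt .
\]
Pairing $\cL v$ with $t^{N-1}v$ expresses the integral of $t^{N-1}(Kv,v)$ in terms of $p$ and $v$. This gives
\[
\int_0^Tt^{N-1}E\,dt\lesssim\iint t^{N-1}Mp^2+\|M^{1/2}v\|^2+E(T)^{1/2}|M^{1/2}v(T)|_2 .
\]
Finally $t^{N-1}\le\eta t^Nd+C_\eta d^{1-N}$. Together with Steps 1 and 2, this proves \eqref{constr}.
\end{proof}

Solutions of the linearized problem on a shorter interval need not satisfy this constraint.

\begin{lemma}\label{packet}
There are $T'<T$ and $W^\sharp\in\cX$, with $\cF'(\tht)W^\sharp=0$ on $[T',T]$, and an associated $u^\sharp$ with $Du^\sharp=-H^\sharp/M$, such that $v^\sharp=u^\sharp/\varpi$ satisfies $E(v^\sharp)(T)>C_\tht E_w(v^\sharp)$.
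\end{lemma}

\begin{proof}
Choose $u^1\in C_c^\infty((0,T]\times\R)$ with $u^1(T)=0$ and $\p_tu^1(T)=h(\xi)\cos k\xi$. Here $h$ is supported in $[-R_1-1,-R_1]$ and $\int M(T)h^2=2$. Taking $R_1$ large and then $k$ large, we make $E(u^1/\varpi)(T)$ close to $1$ and $E_w(u^1/\varpi)$ as small as we wish.

Let $F$ be $\cL u^1$ multiplied by a cut-off in time that vanishes on $[T',T]$ and equals $1$ for $t\le2T'-T$. Let $u^\sharp$ solve $\cL u^\sharp=F$. By Proposition \ref{basic}, $E(u^\sharp-u^1)(T)\to0$ as $T'\to T$. So the strict inequality holds for $T'$ close to $T$.

Put $H^\sharp=-MDu^\sharp$. Then $H^\sharp_t=Ku^\sharp-F-(bH^\sharp)_\xi$, so $u^\sharp$ and $H^\sharp$ are $O(1)$ on $\xi\ge0$. Proposition \ref{recover}, applied on $[T',T]$ with $f=0$, provides $W^\sharp$.
\end{proof}

\subsection{Proof of Theorem \ref{in}}
Write $|W|_T=\sum_{j\le n_2}\|\p_t^jW(T)\|_{n_2}$, where $n_2$ is a large fixed integer. The integer $S$ below is chosen much larger than $n_2$.

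\smallskip
\noindent{\bf Step 1.} There is $\vartheta>1/2$ such that
\begin{equation}\label{holder}
\|W\|_0\lesssim|W|_T^\vartheta\qquad\hbox{if }\ \cF'(\tht)W=0\hbox{ on }I\ \hbox{ and }\ \|W\|_S\lesssim1 .
\end{equation}
To see this, normalize $u$ by $Du=-H/M$ and $u(T,0)=0$. Proposition \ref{constraint} gives $\|M^{1/2}u/\varpi\|\lesssim|W|_T$. Consider a box $I\times[\xi,\xi+1]$ with $\xi\le0$. By \eqref{exps}, the $H^{-1}$ norm of $u_\xi$ on it is $\lesssim|W|_Te^{-(\pi-\del)\xi/3}$. By Lemma \ref{lin}, its $C^{S-n_0}$ norm is $\lesssim e^{\pi\xi/3}$.

Choose $\vartheta>1/2$ such that $3\si:=\pi(1-\vartheta)-(\pi-\del)\vartheta>0$. For $S$ large, interpolation gives $|\na^\alpha u_\xi|\lesssim|W|_T^\vartheta e^{\si\xi}$ for $|\alpha|\le n_2$. On $\xi\ge0$ the same argument gives $|\na^\alpha u|\lesssim|W|_T^\vartheta e^{\be\xi/2}$. Proposition \ref{recover} with $t_1=T$ now yields \eqref{holder}.

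\smallskip
\noindent{\bf Step 2.} Differences of solutions. Let $\tht$ and $\tht+W$ be solutions on $I$ that lie in a small neighbourhood $\cU$ of a given one. Put
\[
W_2=V(\tht)\cF'(\tht)W,\qquad W_1=W-W_2 .
\]
Since $\cF(\tht)=0$, we have $\cF'(\tht)W_1=0$. Fix $m\in(1/\vartheta,2)$. The function $\cF'(\tht)W$ is quadratic in $W$. If $\cU$ is small enough, interpolation therefore gives $\|W_1\|_S\lesssim1$ and $\|W_2\|_0+|W_2|_T\lesssim\|W\|_0^m$. By \eqref{holder},
\[
\|W\|_0\lesssim|W|_T^\vartheta+\|W\|_0^{m\vartheta}.
\]
As $m\vartheta>1$, the last term is absorbed when $\cU$ is small. We conclude that
\begin{equation}\label{tangent}
|W-W_1|_T\lesssim|W|_T^{m\vartheta}.
\end{equation}

\smallskip
\noindent{\bf Step 3.} The final data of the solutions in $\cU$ are nowhere dense in $\cD_+$. Suppose on the contrary that they are dense in a nonempty open set $\mathcal O$. Pick a solution $\tht\in\cU$ with final datum in $\mathcal O$, and take $W^\sharp$ from Lemma \ref{packet}. On $[T',T]$, the norm of $\cF(\tht+\eps W^\sharp)$ is $\lesssim\eps^2$. Lemma \ref{NM} gives solutions
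\[
\tht_\eps=\tht+\eps W^\sharp+o(\eps)\qquad\hbox{on }[T',T].
\]
For small $\eps$ their final data lie in $\mathcal O$. By density, there are solutions $\tht+W^\eps\in\cU$ on all of $I$ with $|W^\eps-\eps W^\sharp|_T=o(\eps)$. By \eqref{tangent}, also $|W_1^\eps/\eps-W^\sharp|_T\to0$.

The functions $W_1^\eps/\eps$ solve the linearized equation on $I$. So they satisfy \eqref{constr}, where we now normalize $u(T,0)=u^\sharp(T,0)$. Letting $\eps\to0$ gives $E(v^\sharp)(T)\le C_\tht E_w(v^\sharp)$. This contradicts Lemma \ref{packet}.

\smallskip
\noindent{\bf Step 4.} Since $\cX$ is separable, countably many neighbourhoods $\cU$ cover the solutions with $c>0$ on $[0,1/j]$, for each integer $j\ge1$. Any solution with datum in $\cD_-$ has $c<0$ on some interval $[0,1/j]$, so its time reversal is one of these. The data that have a solution therefore lie in a countable union of nowhere dense sets. \qed

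\section{Application to waves of small amplitude}

We first show that linear waves really contain the singular function.

\begin{lemma}\label{linear wave}
There are an interval $I$ and $W\in\cX$ such that $\cF'(\be)W=0$ and $\tilde c:=c'(\be)W>0$ on $I$.
\end{lemma}

\begin{proof}
At rest $b=0$, $M=e^{\be\xi}/g$ and $\ga=2\be-\pi$. We use Section 3 with $A=0$ and $f=\varphi(t)f_0(\xi)$, where $\varphi$ and $f_0$ are nonnegative bump functions and $f_0$ is supported in $\xi<-1$. On every bounded time interval we obtain $W\in\cX$, and $u\in\cV$ with
\[
Mu_{tt}+Ku=M\varphi'f_0 .
\]
For $t\ge t_1=\sup\operatorname{supp}\varphi$ we have $\cF'(\be)W=0$. Since $W$ can be replaced by $-W$, it suffices to show that $\tilde c$ does not vanish identically for $t\ge t_1$.

By the proof of Lemma \ref{structure}, $u_\xi=u_1(t)e^{\be\xi}+\tilde ce^{\pi\xi}+O(e^{(\pi+\del)\xi})$ on $\xi\le0$. So $\hat u(s)=\int e^{-s\xi}u\,d\xi$, defined for $-\be/2<\Re s<0$, continues meromorphically to $\Re s<\pi+\del$. It has at most simple poles at $0,\be,\pi$, and its residue at $\pi$ is $-\tilde c/\pi$. For $t\ge t_1$ the equation gives
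\[
\p_t^2\hat u(s-\be)=g\,s\tan s\ \hat u(s),
\]
first for $\be/2<\Re s<\pi/2$ and then by continuation. Let $m(t)=\hat u(-\ga)=\int e^{\ga\xi}u\,d\xi$. Taking $s=\pi-\be$ and $s=\pi$, we find
\[
m''''=-g^2(\pi-\be)\tan(\pi-\be)\,\tilde c .
\]
If $\tilde c$ vanished for $t\ge t_1$, then $m$ would be a polynomial there.

Let $\mathcal A=M^{-1}K$ be the self-adjoint operator on $L^2(Md\xi)$ defined by the form \eqref{Kform}. It is nonnegative and injective. Since $0<\ga<\be/2$, the functional $u\mapsto\int e^{\ga\xi}u$ is bounded on the form domain. Duhamel's formula and the spectral theorem give, for $t\ge t_1$,
\[
m(t)=\iint\varphi(t')\cos\big((t-t')\sqrt\lam\big)\,d\mathfrak m(\lam)\,dt' .
\]
Here $\mathfrak m$ is a finite signed measure on $(0,\infty)$, independent of $\varphi$, with total mass $\int e^{\ga\xi}f_0>0$. So $m$ is bounded and its time average tends to zero. A polynomial with these properties vanishes. But $m(t_1)>0$ if the support of $\varphi$ is short enough. Hence $\tilde c$ does not vanish identically.
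\end{proof}

\begin{proof}[Proof of Theorem \ref{small}]
Let $\cG(w)=A^{-1}\cF(\be+A(W+w))$. Since $\cF(\be)=0$, this map is smooth tame uniformly in $A$. Since $\cF'(\be)W=0$, we have $\|\cG(0)\|_0\lesssim A$. For small $A$ and $w$, the function $\be+A(W+w)$ is admissible and $\tilde b_0$ has a uniform positive lower bound. By Corollary \ref{inverse}, Lemma \ref{NM} applies uniformly in $A$. It gives a zero $w$ of $\cG$ with $\|w\|_n\le C_nA^{9/10}$, which proves the first assertion.

Lemma \ref{linear wave} provides $W$ and $I$. The data of $\tht_A$ lie in $\cD_+$ and converge to rest, and their time reversals lie in $\cD_-$. By Theorem \ref{in} and Baire's theorem, the data without a solution are dense in $\cD_-$. They therefore accumulate at the state of rest.
\end{proof}

\end{document}
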